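\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Log-free zero density estimates with exponent $1+\eps$]{Log-free zero density estimates with exponent $1+\eps$ for Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
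Let $\pi$ and $\pi'$ be unitary cuspidal automorphic representations of $\mathrm{GL}_d$ and $\mathrm{GL}_{d'}$ over a number field $K$. Let $\q$ be the analytic conductor of $L(s,\pi\otimes\pi',K)$, and let $m=\max\{3,dd'[K:\Q]\}$. If $\pi'$ satisfies the Ramanujan conjecture, we show that this $L$-function has $O_\eps(m^3(\q T^m)^{(1+\eps)(1-\sigma)})$ zeros with real part at least $\sigma$ and height at most $T$. This holds for all $\sigma\geq\frac12$, the constant depends only on $\eps$, and the result is unconditional for every standard $L$-function. With no hypothesis on $\pi'$, we prove a log-free estimate with the same exponent of $\q$ when $\pi'$ and $d$ are fixed, and with exponent at most $(2+\eps)m$ in $T$. Examples show that the exponents $1$ and $2$ cannot be lowered for polynomials that satisfy the analogous functional equation and coefficient bounds.
\end{abstract}

\maketitle

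\section{Introduction and statement of results}

Hoheisel's theorem on primes in short intervals and Linnik's theorem on the least prime in a progression both rest on the scarcity of zeros near the line $\re(s)=1$. When only a classical zero-free region is available, one needs a count of zeros that stays bounded at the edge of that region. Such a count is called a \textbf{log-free zero density estimate}. For Dirichlet $L$-functions these estimates are known with small exponents. For instance, Jutila \cite{Jutila} proved that the $L$-functions modulo $q$ have a total of $O_\eps((qT)^{(2+\eps)(1-\sigma)})$ zeros $\beta+i\gamma$ with $\beta\geq\sigma\geq\frac45$ and $|\gamma|\leq T$. In higher degree the known exponents are far larger. We obtain small exponents in every degree.

Let $K$ be a number field of absolute discriminant $D_K$. We write $\mathcal{A}_d(K)$ for the set of unitary cuspidal automorphic representations of $\mathrm{GL}_d(\mathbb{A}_K)$. For $\pi\in\mathcal{A}_d(K)$ and $\pi'\in\mathcal{A}_{d'}(K)$, put
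\[
N_{\pi\otimes\pi'}(\sigma,T)=\#\{\rho=\beta+i\gamma\colon L(\rho,\pi\otimes\pi',K)=0,\ \beta\geq\sigma,\ |\gamma|\leq T\},
\]
counting with multiplicity. Analytic conductors are denoted by $\q(\cdot)$; see \eqref{eq:conductor}. We say that $\pi'$ satisfies the generalized Ramanujan conjecture (GRC) if $\pi'_\p$ is tempered for every prime ideal $\p$.

After work of Kowalski and Michel \cite{KM} and Akbary and Trudgian \cite{AT}, Lemke Oliver and Thorner \cite[Theorem 1.1]{LOT} proved the uniform estimate
\begin{equation}\label{eq:LOT}
N_{\pi\otimes\pi'}(\sigma,T)\ll (d')^2(\mathcal{Q}T^{[K:\Q]})^{c\mathcal{D}(1-\sigma)}
\end{equation}
under GRC for $\pi'$ and a self-duality condition. Here $c$ is an unspecified absolute constant and, in general, $\mathcal{D}=(d+d')^4$ and $\mathcal{Q}=\max\{\q(\pi)\q(\pi'),D_K[K:\Q]^{[K:\Q]}\}$. For $K=\Q$, Soundararajan and Thorner \cite{ST} removed the hypotheses and obtained
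\[
N_{\pi\otimes\pi'}(\sigma,T)\ll_{d,d'}(\q(\pi\otimes\pi')T)^{10^7(dd')^3(1-\sigma)}.
\]
Versions with better uniformity in the degree and the field appear in \cite{HT,Thorner}. More recently, Pascadi and Thorner \cite{PT} proved an unconditional estimate for families. For a single pair, with $\q(\pi)$ exceeding a suitable power of $D_K$, it reads
\[
N_{\pi\otimes\pi'}(\sigma,T)\ll_{d,d',[K:\Q]}\big(\max\{\q(\pi),\q(\pi')\}T^{[K:\Q]}\big)^{543\max\{d,d'\}^3(1-\sigma)}.
\]

Much more is known if one drops the log-free requirement. For a fixed Dedekind zeta function of degree $m\geq3$, Heath-Brown \cite{HB1} obtained the bound $T^{m(1-\sigma)+o(1)}$; see \cite{MS} for the Selberg class. For fixed $\pi$ and $\pi'$, it is shown in \cite{PT} that
\[
N_{\pi\otimes\pi'}(\sigma,T)\ll \big(T^{(d+d')d'[K:\Q]+4}\big)^{\frac{1-\sigma}{3-2\sigma}+o(1)}.
\]
Our first theorem attains Heath-Brown's exponent in log-free form, uniformly in the conductor, the degrees and the field.

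\begin{theorem}\label{thm:main}
Let $\pi\in\mathcal{A}_d(K)$ and $\pi'\in\mathcal{A}_{d'}(K)$, and let $m=\max\{3,dd'[K:\Q]\}$. Suppose that $\pi'$ satisfies GRC. If $\eps>0$, $T\geq1$ and $\frac12\leq\sigma\leq1$, then\footnote{All implied constants are effectively computable and depend only on the parameters shown as subscripts.}
\[
N_{\pi\otimes\pi'}(\sigma,T)\ll_\eps m^3\big(\q(\pi\otimes\pi')T^m\big)^{(1+\eps)(1-\sigma)}.
\]
\end{theorem}

\begin{corollary}\label{cor:standard}
If $\min\{d,d'\}=1$ or $dd'\leq6$, then the conclusion of Theorem \ref{thm:main} holds unconditionally. In particular, if $\pi\in\mathcal{A}_d(K)$ and $m=\max\{3,d[K:\Q]\}$, then
\[
N_{\pi}(\sigma,T)\ll_\eps m^3\big(\q(\pi)T^m\big)^{(1+\eps)(1-\sigma)}.
\]
\end{corollary}

Our second theorem needs no hypothesis, and it has no factor depending on the degree.

\begin{theorem}\label{thm:uncond}
For every $\eps>0$ there is an effectively computable $C=C(\eps)$ with the following property. Let $\pi\in\mathcal{A}_d(K)$ and $\pi'\in\mathcal{A}_{d'}(K)$, and let
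\[
A=\max\{3,\ dd'[K:\Q],\ 2(d')^2[K:\Q]\}.
\]
If $T\geq1$ and $\frac12\leq\sigma\leq1$, then
\[
N_{\pi\otimes\pi'}(\sigma,T)\ll_\eps\big(\q(\pi\otimes\pi')\,\q(\pi\otimes\tilde\pi)^{\eps}\,\q(\pi'\otimes\tilde\pi')^{C}\,T^{A}\big)^{(1+\eps)(1-\sigma)}.
\]
\end{theorem}

\begin{remarks}
1. By symmetry we may take $d\geq d'$, and then $A\leq2m$. If $d\geq2d'$, then $A=m$.

2. By Lemma \ref{lem:conductor}, Theorem \ref{thm:uncond} gives
\[
N_{\pi\otimes\pi'}(\sigma,T)\ll_{\eps,d,\pi'}\big(\q(\pi\otimes\pi')T^A\big)^{(1+\eps)(1-\sigma)}
\]
unconditionally and uniformly in $\pi$.

3. Take $\eps=1$ and use the standard bound $\log\q(\pi\otimes\pi')\ll d'\log\q(\pi)+d\log\q(\pi')$. This gives, with absolute constants,
\[
N_{\pi\otimes\pi'}(\sigma,T)\ll\big(\q(\pi)\q(\pi')T^{d'[K:\Q]}\big)^{c(d+d')(1-\sigma)}.
\]
This contains \eqref{eq:LOT}, without GRC, self-duality or the factor $[K:\Q]^{[K:\Q]}$.
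\end{remarks}

One may ask whether the exponent $1$ can be lowered, and whether it holds for all pairs without GRC. Our proofs use the functional equation together with bounds for the coefficients at prime powers. Under GRC the coefficients of $\pi'\otimes\tilde\pi'$ are bounded on both sides, while without GRC we use only that they are nonnegative. In the function field model, where $\mathcal{P}(q^{-s})$ has conductor $q^{2g}$, these two kinds of information cannot give exponents below $1$ and $2$, respectively.

\begin{theorem}\label{thm:sharp}
Fix $q\geq2$. Let $\mathcal{C}_2$ be the set of real polynomials $\mathcal{P}(z)=\prod_{j=1}^{2g}(1-\alpha_jz)$, with $g\geq1$ and all $|\alpha_j|<q$, such that
\[
\mathcal{P}(z)=q^gz^{2g}\mathcal{P}\Big(\frac1{qz}\Big)\qquad\text{and}\qquad q^k-\sum_j\alpha_j^k\geq0\quad(k\geq1).
\]
Let $\mathcal{C}_1$ be the subset on which $|\sum_j\alpha_j^k|\leq q^k$ for all $k\geq1$. If $\nu\in\{1,2\}$ and $0\leq c<\nu$, then
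\[
\#\{j\colon|\alpha_j|\geq q^\sigma\}\big/(q^{2g})^{c(1-\sigma)}
\]
is unbounded as $\mathcal{P}$ ranges over $\mathcal{C}_\nu$ and $\sigma$ over $[\frac12,1]$.
\end{theorem}

Theorem \ref{thm:sharp} indicates a limit of the method. It says nothing about actual automorphic $L$-functions, which are expected to satisfy the Riemann hypothesis. It suggests that the natural unconditional target is $(\q(\pi\otimes\pi')T^m)^{(2+\eps)(1-\sigma)}$. Theorem \ref{thm:uncond} reaches this in $T$ and does better in $\pi$. We do not reach it when $\pi'$ varies and is not known to satisfy GRC, because the exponent $C(\eps)$ is large.

The log-free estimates in \cite{LOT,PT,ST} detect zeros by Tur\'an's power sum method, which requires very long sums over primes. We instead compare the $L$-function with a truncated Euler product, an idea that goes back to Bohr and Landau \cite{BL}. The comparison is made in a small box around each zero, using a convexity bound for the \emph{ratio} $L(1-u+it)/L(1+u+it)$, so that no logarithm is lost. It detects the zero with primes only slightly beyond the square root of the conductor. We then count large values by the method of Hal\'asz and Montgomery \cite{Montgomery}, with the usual raising to powers and Huxley's subdivision \cite{Huxley}. In this step the same ratio replaces the Selberg sieve.

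Section \ref{sec:prelim} collects the analytic facts that we need. Section \ref{sec:density} proves Theorems \ref{thm:main} and \ref{thm:uncond} and Corollary \ref{cor:standard}, and Section \ref{sec:sharp} proves Theorem \ref{thm:sharp}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions and notation}

Write $s=\sigma+it$, $L(s)=L(s,\pi\otimes\pi',K)$, $\ell=dd'[K:\Q]$ and $m=\max\{3,\ell\}$. For the following facts, see \cite[Section 1]{Brumley}, \cite{Shahidi} and \cite[Section 2]{ST}.

The Euler product of $L(s)$ converges absolutely for $\sigma>1$, and $L(s)\neq0$ for $\sigma\geq1$. Either $L(s)$ is entire, and we set $r=t_0=0$, or its only singularity is a simple pole at a point $1+it_0$, and we set $r=1$. The arithmetic conductor is $q=D_K^{dd'}\prod_\p\mathrm{N}\p^{\mathrm{Ar}(\pi_\p\times\pi'_\p)}$. There are $\kappa_1,\dots,\kappa_\ell$ with $\re\kappa_j>-1$ such that, with $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$, the function
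\[
\xi(s)=\big((s-it_0)(s-1-it_0)\big)^rq^{s/2}L(s)\prod_{j=1}^\ell\Gamma_\R(s+\kappa_j)
\]
is entire of order $1$ and equals $\overline{\xi(1-\bar s)}$ up to a constant of modulus $1$. We set
\begin{equation}\label{eq:conductor}
\q=\q(\pi\otimes\pi')=q\prod_{j=1}^\ell(|\kappa_j|+3)\geq3^\ell.
\end{equation}
The Hadamard factorization \cite[Section 5.3]{IK} gives
\begin{equation}\label{eq:hadamard}
\re\frac{\xi'}{\xi}(s)=\sum_{\xi(\rho)=0}\re\frac1{s-\rho}.
\end{equation}

Write the functional equation as $L(s)=X(s)\overline{L(1-\bar s)}$. Let $B\geq1$ and $-B\leq\sigma\leq\frac12$. Suppose that $\sigma\leq-1/B$, or that $|t+\im\kappa_j|\geq1/B$ for all $j$. Then Stirling's formula gives
\begin{equation}\label{eq:stirling}
|X(s)|=q^{\frac12-\sigma}\prod_{j=1}^\ell\Big|\frac{\Gamma_\R(1-\sigma+it+\kappa_j)}{\Gamma_\R(\sigma+it+\kappa_j)}\Big|\leq e^{O_B(\ell)}\big(\q(|t|+3)^\ell\big)^{\frac12-\sigma}.
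\end{equation}

Collecting ideals of equal norm, define $a(n)$ and $S(v)$ by
\[
-\frac{L'}{L}(s)=\sum_{n\geq2}\frac{a(n)}{n^s},\qquad S(v)=\sum_{n\geq2}\frac{|a(n)|}{n^{1+v}}\quad(v>0).
\]
The objects $L_1,\ell_1,\q_1,a_1,S_1$ are defined in the same way for $\pi\otimes\tilde\pi$, and $L_2,\ell_2,\q_2,a_2,S_2$ for $\pi'\otimes\tilde\pi'$. Both $L_1$ and $L_2$ have a simple pole at $s=1$, and $a_1(n),a_2(n)\geq0$. Moreover,
\begin{equation}\label{eq:brumley}
|a(n)|^2\leq a_1(n)a_2(n),\qquad\text{so that}\qquad S(v)^2\leq S_1(v)S_2(v).
\end{equation}
At a power of a single prime ideal, ramified or not, this is Brumley's inequality \cite[Lemma 2.2 and Appendix]{ST}, whose proof is local. It passes to $a(n)$ by the Cauchy--Schwarz inequality. If $\pi'$ satisfies GRC, then the local roots of $L_2$ have modulus at most $1$, and hence
\begin{equation}\label{eq:GRC}
a_2(n)\leq\ell_2\Lambda(n),
\end{equation}
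where $\Lambda$ is the von Mangoldt function.

\subsection{Preliminary lemmas}

The first two lemmas are variants of \cite[Lemmas 2.1 and 2.3]{ST}.

\begin{lemma}\label{lem:conductor}
We have $\log\q_1\ll(d/d')\log\q$ and $\log\q_2\ll(d'/d)\log\q$.
\end{lemma}

\begin{proof}
By symmetry it suffices to prove the first bound. It is clear for the power of $D_K$. At a prime ideal, Bushnell and Henniart \cite[Corollary B]{BH} give
\[
\mathrm{Ar}(\pi_\p\times\tilde\pi_\p)/d^2\leq2\,\mathrm{Ar}(\pi_\p\times\pi'_\p)/(dd').
\]

At an archimedean place, restrict the Langlands parameters to $\mathbb{C}^\times$. For $\pi\otimes\pi'$ and $\pi\otimes\tilde\pi$ they become sums of characters $z^{\nu+k/2}\bar z^{\nu-k/2}$ with $k\in\mathbb{Z}$ and $|\re\nu|<1$. Each character accounts for one or two of the $\kappa_j$, which equal $\nu+|k|/2+O(1)$. It therefore contributes $\asymp\log(3+|p|)$ to the logarithm of the conductor, where $p=\nu+k/2$. Let $p_1,\dots,p_d$ and $p'_1,\dots,p'_{d'}$ be the exponents of $z$ for $\pi$ and $\pi'$. The exponents for $\pi\otimes\tilde\pi$ are the $p_i-p_j$, those for $\pi\otimes\pi'$ are the $p_i+p'_h$, and
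\[
\log(3+|p_i-p_j|)\leq\log(3+|p_i+p'_h|)+\log(3+|p_j+p'_h|).
\]
Sum over $i,j$ and average over $h$.
\end{proof}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $\sigma>1$, then
\[
-\re\frac{L'}{L}(s)+\sum_{\substack{L(\rho)=0\\ \beta>0}}\re\frac1{s-\rho}\leq\re\frac{r}{s-1-it_0}+O\big(\log(\q(|s|+3)^\ell)\big).
\]
\item If $v>0$ and $i\in\{1,2\}$, then $S_i(v)\leq1/v+O(\log\q_i)$.
\item If $0<\eta\leq\frac12$, $T\geq1$ and $|t|\leq T$, then the number of zeros of $L(s)$ with $\beta\geq1-\eta$ and $|\gamma-t|\leq\eta$ is $\ll1+\eta S(\eta)+\eta\log(\q T^\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\re z>0$ we have $(\Gamma_\R'/\Gamma_\R)(z)=-1/z+O(\log(|z|+3))$. The zeros of $L$ with $\beta>0$ are zeros of $\xi$ or lie among the $-\kappa_j$, so part (1) follows from \eqref{eq:hadamard}. Part (2) for $v\leq1$ follows by applying part (1) to $L_i$ at $s=1+v$, and for $v>1$ by monotonicity. For part (3), take $s=1+\eta+it$; each zero in question contributes $\gg1/\eta$ to the sum.
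\end{proof}

The next lemma is the convexity bound mentioned in the introduction. Its right side tends to $1$ as $u\to0$. In that limit it becomes an inequality for $\re(L'/L)$ of the kind used by Heath-Brown \cite{HB2}.

\begin{lemma}\label{lem:ratio}
If $0<\eps\leq1$, $0<u\leq1$ and $t\in\R$, then
\[
\Big|\frac{L(1-u+it)}{L(1+u+it)}\Big|\leq\big(\q(|t|+3)^\ell\big)^{(1+\eps)u/2}\exp\big(O_\eps(u\ell+uS(\eps))\big).
\]
\end{lemma}

\begin{proof}
Let $f(s)=L(s)/\overline{L(2-\bar s)}$. The denominator does not vanish for $\sigma\leq1$, and the possible poles at $1+it_0$ cancel. So $f$ is holomorphic for $\sigma\leq1$, and $|f(1+it)|=1$. Integrating \eqref{eq:hadamard} horizontally gives
\[
\Big|\frac{\xi(s)}{\xi(2-\bar s)}\Big|=\prod_{\xi(\rho)=0}\Big|\frac{s-\rho}{2-\bar s-\rho}\Big|\leq1\qquad(\sigma\leq1).
\]
By Stirling's formula, $f$ therefore has polynomial growth in the strip $-\eps\leq\sigma\leq1$. Since $|\log L(s)|\leq2S(\eps)$ for $\sigma\geq1+\eps$, we deduce from \eqref{eq:stirling} that
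\[
|f(s)|\leq e^{O_\eps(\ell)+4S(\eps)}\big(\q|s+3|^\ell\big)^{\frac12+\eps}\qquad(\sigma=-\eps).
\]
By Rademacher's form of the Phragm\'en--Lindel\"of principle \cite[Theorem 2]{Rademacher}, $|f(s)|$ is bounded on $\sigma=1-u$ by the same expression raised to the power $u/(1+\eps)$. Finally, $(\frac12+\eps)/(1+\eps)\leq(1+\eps)/2$.
\end{proof}

\section{The zero density estimate}\label{sec:density}

Throughout this section, $0<\eps\leq\frac1{10}$ and $U=10/\eps$. We call a finite set of points $\sigma+it$ \textbf{$(\eta,R,T)$-spaced} if
\[
1-(1+\eps)\eta\leq\sigma\leq1+R\eta\qquad\text{and}\qquad|t|\leq RT
\]
at each point, and the ordinates of distinct points differ by at least $\eta$. The theorems follow from two propositions. The first converts zeros into large values of a sum over prime powers.

\begin{proposition}\label{prop:detect}
There are $R\geq1$ and $\delta_1>0$, depending only on $\eps$, with the following property. Let $T\geq1$, $\cL\geq\log(\q T^\ell)$, $0<\eta\leq\max\{1/m,1/U\}$ and $\lambda=\eta\cL$. Suppose that
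\begin{equation}\label{eq:hyp1}
\lambda\geq1/\delta_1,\qquad\ell+S(\eps)\leq\delta_1\cL,\qquad\eta S(\eta)\leq e^{4\lambda}.
\end{equation}
Put $Y=e^{(1/2+3\eps)\cL}$ and $P(s)=\sum_{n\leq Y}a(n)n^{-s}$. Then there is an $(\eta,R,T)$-spaced set $\cS$ on which $|P(s)|\geq\delta_1\cL$, such that
\[
N_{\pi\otimes\pi'}(1-\eta,T)\ll_\eps(\lambda+\eta S(\eta))(1+|\cS|).
\]
\end{proposition}

The second counts the large values.

\begin{proposition}\label{prop:large}
For every $B\geq1$ there is $\delta_2>0$, depending only on $\eps$ and $B$, with the following property. Let $A\geq\max\{3,2\ell_2\}$ be an integer, let $H\geq1$ and $\eta>0$, and put $\cM=A\log H$ and $\mu=\eta\cM$. Suppose that
\begin{equation}\label{eq:hyp2}
\mu\geq1/\delta_2,\qquad\log\q_2\leq\delta_2\cM,\qquad\eta\leq\max\{1/A,1/\mu\}.
\end{equation}
Let $b(n)$ and $w(n)\geq0$ be supported on $2\leq n\leq e^{(1/2+3\eps)\cM}$, with
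\[
|b(n)|^2\leq w(n)a_2(n),\qquad\sum_n\frac{w(n)}n\leq B\cM.
\]
Then every $(\eta,B,H)$-spaced set on which $|\sum_nb(n)n^{-s}|\geq\cM/B$ has at most $e^{(1+O(\eps))\mu}$ elements.
\end{proposition}

The propositions are proved in Sections \ref{sec:detect} and \ref{sec:large}.

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:uncond}}

We may assume that $\eps$ is small, and it suffices to obtain the exponent $1+O(\eps)$ in place of $1+\eps$. We write $\eta$ for the quantity $1-\sigma$ in the theorems, and $N=N_{\pi\otimes\pi'}(1-\eta,T)$.

\begin{proof}[Proof of Theorem \ref{thm:uncond}]
Let $\cL=\log(\q\,\q_1^\eps\q_2^CT^A)$ with $C\geq1$, and let $\lambda=\eta\cL$. We have $\ell^2=\ell_1\ell_2$. By \eqref{eq:conductor}, \eqref{eq:brumley} and Lemma \ref{lem:basic}(2),
\[
\ell+S(\eps)\ll_\eps\sqrt{\log\q_1\log\q_2}\ll_\eps\frac{\cL}{\sqrt C},\qquad\eta S(\eta)\ll_\eps1+\lambda,\qquad\sum_{n\leq e^{\cL}}\frac{a_1(n)}n\ll_\eps\cL,
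\]
where the implied constants are independent of $C$.

Choose $B=B(\eps)$ larger than $R$, $1/\delta_1$ and the last implied constant. This determines $\delta_2$. Next choose $\lambda_0=\lambda_0(\eps)\geq U$ large, and then $C=C(\eps)\geq2\lambda_0$ large. Then \eqref{eq:hyp1} holds whenever $\lambda\geq\lambda_0$, and so do the first two conditions of \eqref{eq:hyp2} with $\cM=\cL$. Since $N$ is nondecreasing in $\eta$ and $\lambda_0/\cL\leq\frac12$, we may assume that $\lambda\geq\lambda_0$.

If $\eta>\max\{1/A,1/\lambda\}$, then $T\leq e^{\cL/A}\leq e^\lambda$, and Lemma \ref{lem:basic}(3) gives $N\ll_\eps\lambda T/\eta\leq\lambda^2e^\lambda$. Otherwise Proposition \ref{prop:detect} applies. So does Proposition \ref{prop:large}, with $H=e^{\cL/A}\geq T$ and with $b$ and $w$ the restrictions of $a$ and $a_1$ to $n\leq Y$. Together they give $N\ll_\eps\lambda e^{(1+O(\eps))\lambda}$. In both cases $N\ll_\eps e^{(1+O(\eps))\lambda}$.
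\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cL=\log(\q T^m)$, $\lambda=\eta\cL$ and $H=e^{\cL/m}\geq T$. Note that $\log H\gg1$. Lemmas \ref{lem:conductor} and \ref{lem:basic}(2) and \eqref{eq:brumley} give
\begin{equation}\label{eq:local}
\eta S(\eta)\ll\big(1+\tfrac d{d'}\lambda\big)^{1/2}\big(1+\tfrac{d'}d\lambda\big)^{1/2}\ll\sqrt m\,(1+\lambda).
\end{equation}
By Lemma \ref{lem:basic}(3) with $\eta=\frac12$, we always have $N\ll m^{3/2}H\log H$. This suffices if $H\ll_\eps1$. So we assume that $H$ is large in terms of $\eps$. We will show that
\begin{equation}\label{eq:goal}
N\ll_\eps m^{5/2}e^{(1+O(\eps))\lambda}\qquad\text{for }\lambda\geq\max\{\lambda_0,\tfrac14\log m\},
\end{equation}
where $\lambda_0=\lambda_0(\eps)$ is large. For smaller $\lambda$, monotonicity then gives $N\ll_\eps m^{11/4+O(\eps)}\leq m^3$. If $\eta\geq1/m$, then $H\leq e^\lambda$, and \eqref{eq:goal} follows from the bound $N\ll m^{3/2}H\log H$. Assume therefore that $\eta<1/m$.

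Put $w(n)=\ell_2a_1(n)/m^2$. We have $\ell_2\leq m^2$ and $\ell_2d/d'\leq m$. Hence \eqref{eq:brumley}, \eqref{eq:GRC} and Lemmas \ref{lem:conductor} and \ref{lem:basic}(2) give
\begin{equation}\label{eq:w}
|a(n)|^2\leq m^2w(n)\Lambda(n),\qquad\sum_n\frac{w(n)}{n^{1+v}}\ll\frac1v+\log H\quad(v>0).
\end{equation}
In particular, $\ell+S(\eps)\ll_\eps m\sqrt{\log H}=\cL/\sqrt{\log H}$. Together with \eqref{eq:local}, this verifies \eqref{eq:hyp1}. Let $\cS$ be the set given by Proposition \ref{prop:detect}. By \eqref{eq:local}, it remains to show that $|\cS|\ll_\eps m^2e^{(1+O(\eps))\lambda}$.

Write $P=P^\flat+P^\sharp$, where $P^\flat$ contains the terms with $n\leq H^{3/2}$. Let $\cS^\flat$ and $\cS^\sharp$ be the subsets of $\cS$ on which $|P^\flat|$ and $|P^\sharp|$, respectively, are at least $\delta_1\cL/2$. Their union is $\cS$.

To count $\cS^\flat$, apply Proposition \ref{prop:large} to $P^\flat/m$ with the Riemann zeta function in the role of $L_2$. Thus $a_2=\Lambda$, $\ell_2=1$ and $\q_2=3$ in that proposition, and we take $A=3$ and $\cM=3\log H\leq\cL$. By \eqref{eq:w}, we may take $B$ to depend only on $\eps$. In place of $\eta$ we use
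\[
\eta_1=\max\{\eta,1/(\delta_2\cM)\}\leq\tfrac13.
\]
Since $\eta_1/\eta\ll_\eps m$, the set $\cS^\flat$ splits into $O_\eps(m)$ sets that are $(\eta_1,B,H)$-spaced. Therefore
\[
|\cS^\flat|\ll_\eps m\,e^{(1+O(\eps))\eta_1\cM}\ll_\eps m\,e^{(1+O(\eps))\lambda}.
\]

To count $\cS^\sharp$, let $V=(R+1)H$. Gallagher's lemma \cite[Theorem 1]{Gallagher} states that
\[
\int_{-V}^V\Big|\sum_nc_nn^{-it}\Big|^2dt\ll V^2\int_0^\infty\Big|\sum_{x<n\leq xe^{1/V}}c_n\Big|^2\frac{dx}x.
\]
If $x\geq H^{3/2}/2$, then $x/V\geq x^{1/4}$. The Brun--Titchmarsh inequality, with a trivial bound for higher prime powers, then gives $\sum_{x<n\leq xe^{1/V}}\Lambda(n)/n\ll1/V$. By the Cauchy--Schwarz inequality and \eqref{eq:w}, it follows that for $\sigma\geq1-(1+2\eps)\eta$,
\[
\int_{-V}^V|P^\sharp(\sigma+it)|^2dt\ll m^2\sum_{n\leq Y}w(n)n^{1-2\sigma}\ll m^2\cL\,e^{(1+O(\eps))\lambda}.
\]
The discs of radius $\eps\eta$ about the points of $\cS^\sharp$ are disjoint, and they lie in a vertical strip of width $O_\eps(\eta)$. Since $|P^\sharp|^2$ is subharmonic,
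\[
|\cS^\sharp|\,\eta^2\cL^2\ll_\eps\eta\,m^2\cL\,e^{(1+O(\eps))\lambda}.
\]
As $\eta\cL\geq1$, this proves \eqref{eq:goal}.
\end{proof}

\subsection{Zero detection: The proof of Proposition \ref{prop:detect}}\label{sec:detect}

Put
\[
u=U\eta,\qquad\alpha=1-(1+\eps)\eta,\qquad y=e^{(1/2+2\eps)\cL},
\]
and note that $\eps u\cL=10\lambda$. We will choose $R\geq U$ in terms of $\eps$, and then $\delta_1$. In this subsection, $o(1)$ denotes a quantity that tends to $0$ with $\delta_1$, at a rate depending only on $\eps$ and $R$. By \eqref{eq:hyp1}, any factor bounded in terms of $\eps$ and $R$ is at most $e^{o(\lambda)}$.

Call $t_0$ an \emph{exceptional ordinate}. If $u>1$, call the numbers $-\im\kappa_j$ exceptional as well. In that case $1/U<\eta\leq1/m$, so $\ell<U$. Thus there are always at most $U+1$ exceptional ordinates.

\begin{lemma}\label{lem:detect}
Assume the hypotheses of Proposition \ref{prop:detect}. Let $\rho=\beta+i\gamma$ be a zero of $L(s)$ with $\beta\geq1-\eta$ and $|\gamma|\leq T$, such that $\gamma$ is at distance at least $(R+1)\eta$ from every exceptional ordinate. Then $|P(s)|\geq\delta_1\cL$ at some point of the rectangle
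\begin{equation}\label{eq:box}
\alpha\leq\sigma\leq1+u,\qquad|t-\gamma|\leq R\eta.
\end{equation}
\end{lemma}

To deduce the proposition, take a maximal set of such zeros whose ordinates differ pairwise by at least $(2R+1)\eta$. The points supplied by the lemma form an $(\eta,R,T)$-spaced set $\cS$. The ordinate of every zero counted by $N_{\pi\otimes\pi'}(1-\eta,T)$ is within $(2R+1)\eta$ of a chosen ordinate or an exceptional one. Lemma \ref{lem:basic}(3) now gives the required bound.

\begin{proof}[Proof of Lemma \ref{lem:detect}]
Suppose that $|P(s)|<\delta_1\cL$ throughout \eqref{eq:box}. All points below satisfy $|t-\gamma|\leq R\eta$ and $|\sigma|\leq U$, so $\log(\q(|s|+3)^\ell)\leq(1+o(1))\cL$. Define the entire function $G$ and the number $G_0$ by
\[
G(s)=\exp\Big(\sum_{n\leq Y}\frac{a(n)}{n^s\log n}\Big),\qquad G_0=|G(\rho)|>0.
\]
We measure everything relative to $G_0$.

\emph{Step 1: pointwise bounds.} Since $G'/G=-P$, we have
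\begin{equation}\label{eq:G}
|G(s)|=e^{o(\lambda)}G_0\qquad(\alpha\leq\sigma\leq1+u).
\end{equation}
On the line $\sigma=1+u$, \eqref{eq:hyp1} gives
\[
|\log L(s)-\log G(s)|\leq\frac{Y^{\eta-u}S(\eta)}{\log Y}\leq Y^{-u}e^{5\lambda}\leq1.
\]
Hence
\begin{equation}\label{eq:LG}
|L(s)-G(s)|\leq Y^{-u}e^{5\lambda+o(\lambda)}G_0,\qquad|L(s)|\leq e^{o(\lambda)}G_0\qquad(\sigma=1+u).
\end{equation}
Let $\sigma_0=1-u$ if $u\leq1$, and $\sigma_0=-u$ if $u>1$. Then
\begin{equation}\label{eq:crude}
|L(s)|\leq e^{O(U\lambda)+o(\lambda)}G_0\qquad(\sigma_0\leq\sigma\leq1+u),
\end{equation}
with an absolute $O$-constant. Indeed, $|t-t_0|\geq\eta\geq1/\cL$, so Lemma \ref{lem:basic}(1) gives $-\re(L'/L)(s)\leq O(\cL)$ for $1<\sigma\leq1+u$. Integrating this and using \eqref{eq:LG} proves \eqref{eq:crude} for $\sigma\geq1$. Lemma \ref{lem:ratio} extends it to $\sigma\geq1-\min\{u,1\}$. If $u>1$, then $\cL<U\lambda$, and the functional equation and \eqref{eq:stirling} with $B=U$ cover $-u\leq\sigma\leq0$.

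\emph{Step 2: the kernel.} Put $\theta=\eps/(16U^2)$, and define
\[
\Phi(s)=\frac{y^{s-\rho}}{s-\rho}\exp\Big(\theta\lambda\frac{(s-\rho)^2}{\eta^2}\Big),\qquad I_\sigma(F)=\frac1{2\pi i}\int_{\sigma+i(\gamma-R\eta)}^{\sigma+i(\gamma+R\eta)}F(s)\Phi(s)\,ds.
\]
For $\sigma_0\leq\sigma\leq1+u$ we have $|\sigma-\beta|\leq2u$. So the exponential in $\Phi$ has modulus at most
\[
\exp\big(\eps\lambda/4-\theta\lambda(t-\gamma)^2/\eta^2\big).
\]
Call a quantity \emph{negligible} if its modulus is at most $e^{-\eps\lambda/4+o(\lambda)}G_0$.

We fix $R=R(\eps)$ so that $\theta R^2/U$ exceeds a large absolute constant. If $F$ obeys a bound of the form \eqref{eq:crude}, then the integrals of $F\Phi$ along the horizontal lines $t=\gamma\pm R\eta$ are negligible. So we may shift contours, at the cost of residues and negligible errors. Every vertical segment used below is at distance at least $\eps\eta$ from $\rho$. Hence $I_\sigma(F)$ is negligible provided that, on the segment,
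\begin{equation}\label{eq:test}
|F(s)|\,y^{\sigma-\beta}\leq e^{-\eps\lambda/2+o(\lambda)}G_0.
\end{equation}

\emph{Step 3: comparison of $L$ and $G$.} Since $y^{\alpha-\beta}\leq e^{-\eps\lambda/2}$, the integral $I_\alpha(G)$ is negligible by \eqref{eq:G}. By the residue theorem, so is $I_{1+u}(G)-G(\rho)$. Next, $I_{1+u}(L-G)$ is negligible by \eqref{eq:LG}, because
\[
y^{u+\eta}Y^{-u}e^{5\lambda}=y^\eta e^{-5\lambda}\leq e^{-4\lambda}.
\]
Finally, $L\Phi$ has no pole with $|t-\gamma|\leq R\eta$, since $L(\rho)=0$. So $I_{1+u}(L)-I_{\sigma_0}(L)$ is negligible. Altogether, $I_{\sigma_0}(L)-G(\rho)$ is negligible.

\emph{Step 4: $I_{\sigma_0}(L)$ is negligible.} Suppose first that $u\leq1$. By Lemma \ref{lem:ratio}, \eqref{eq:hyp1} and \eqref{eq:LG}, on $\sigma=1-u$ we have
\[
|L(s)|\,y^{\sigma-\beta}\leq e^{(1+\eps)u\cL/2+o(\lambda)}y^{\eta-u}G_0\leq e^{-14\lambda+o(\lambda)}G_0,
\]
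which implies \eqref{eq:test}.

Now suppose that $u>1$, and put $G^*(s)=X(s)\overline{G(1-\bar s)}$. Since $\eta\leq\frac13$, we have $1-\alpha<\frac12<\frac23\leq\beta$. We have avoided the exceptional ordinates, so $G^*\Phi$ is holomorphic for $-u\leq\sigma\leq1-\alpha$. In this range, \eqref{eq:stirling} gives $|X(s)|\leq e^{(1/2-\sigma)\cL+o(\lambda)}$. By \eqref{eq:G}, $G^*$ therefore obeys a bound of the form \eqref{eq:crude} there. On $\sigma=-u$, the functional equation and \eqref{eq:LG} give
\[
|L(s)-G^*(s)|\,y^{\sigma-\beta}\leq e^{(1/2+u)\cL+5\lambda+o(\lambda)}(yY)^{-u}y^{-\beta}G_0\leq e^{-44\lambda+o(\lambda)}G_0.
\]
On $\sigma=1-\alpha$, \eqref{eq:G} and $y\geq e^{\cL/2}$ give
\[
|G^*(s)|\,y^{\sigma-\beta}\leq e^{(1/2-\sigma)\cL+(\sigma-\beta)\cL/2+o(\lambda)}G_0=e^{(\alpha-\beta)\cL/2+o(\lambda)}G_0.
\]
Both bounds imply \eqref{eq:test}. Thus $I_{-u}(L-G^*)$ and $I_{1-\alpha}(G^*)$ are negligible. Shifting the contour for $G^*$ shows that $I_{-u}(L)$ is negligible.

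Steps 3 and 4 show that $G(\rho)$ is negligible, that is, $1\leq e^{-\eps\lambda/4+o(\lambda)}$. This is false once $\delta_1$ is small enough.
\end{proof}

\subsection{Large values: The proof of Proposition \ref{prop:large}}\label{sec:large}

In this subsection, $o(1)$ denotes a quantity that tends to $0$ with $\delta_2$, at a rate depending only on $\eps$ and $B$. Let $\cS$ be a nonempty set as in the proposition.

\emph{Step 1: reduction to one block.} For integers $h\geq1$, let $E_h$ be the interval $(e^{(h-1)/\eta},e^{h/\eta}]$, and let $P_h(s)=\sum_{n\in E_h}b(n)n^{-s}$. Only $h\leq(\frac12+4\eps)\mu$ occur. By Lemma \ref{lem:basic}(2) and \eqref{eq:hyp2},
\[
\sum_{n\in E_h}\frac{a_2(n)}n\leq eS_2(\eta/h)\ll\frac h\eta+\log\q_2\ll h\delta_2\cM.
\]
So the Cauchy--Schwarz inequality gives $|P_h(s)|\ll e^{2h}\sqrt{Bh\delta_2}\,\cM$ on $\cS$. The blocks with $h\leq h_0=\frac1{10}\log(1/\delta_2)$ therefore contribute $o(\cM)$ in total. Also $\sum_{h>h_0}h^{-2}=o(1)$. Hence for each $s\in\cS$ there is an $h>h_0$ such that
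\begin{equation}\label{eq:block}
|P_h(s)|\geq\cM/h^2.
\end{equation}
At the cost of a factor $\mu=e^{o(\mu)}$, we may assume that $h$ is the same at all points of $\cS$.

\emph{Step 2: raising to a power.} Let $k=\lfloor(\frac12+4\eps)\mu/h\rfloor\geq1$ and $x=e^{kh/\eta}$. Then
\begin{equation}\label{eq:x}
(\tfrac14+2\eps)\cM\leq\log x\leq(\tfrac12+4\eps)\cM.
\end{equation}
Since $h>h_0$, we have $k=o(\mu)$ and $h^k=e^{o(\mu)}$. Write $(P_h(s)/\cM)^k=\sum_nc(n)n^{-s}$. Let $c_1$ and $c_2$ be the $k$-fold Dirichlet convolutions of $w\mathbf{1}_{E_h}/\cM$ and $a_2\mathbf{1}_{E_h}/\cM$, respectively. All three sequences are supported on $(xe^{-k/\eta},x]$, and
\begin{equation}\label{eq:c}
|c(n)|^2\leq c_1(n)c_2(n),\qquad\sum_n\frac{c_1(n)}n\leq B^k=e^{o(\mu)}.
\end{equation}

\emph{Step 3: a majorant.} Let $u=\min\{U\eta,1\}\geq\eta$, and define
\[
F(s)=\frac{L_2(s)}{L_2(s+2u)}=\exp\Big(\sum_{n\geq2}\frac{a_2(n)(1-n^{-2u})}{n^s\log n}\Big)=\sum_{n\geq1}\frac{f(n)}{n^s}.
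\]
The series in the exponential has nonnegative coefficients. For $n\in E_h$ we have $1-n^{-2u}\geq\frac12$ and $\log n\leq\cM/k$. Keeping only the $k$-th term of the exponential series, we obtain
\begin{equation}\label{eq:major}
f(n)\geq\frac{(k/2)^k}{k!}c_2(n)\geq2^{-k}c_2(n).
\end{equation}

In the half-plane $\sigma\geq1-u$, the function $F$ has polynomial growth, and its only singularity is a simple pole at $s=1$. Lemma \ref{lem:basic}(2) gives
\[
\frac{d}{dv}\log\big(vL_2(1+v)\big)=\frac1v-S_2(v)\geq-O(\log\q_2).
\]
Integrating over $0<v\leq2u$ and using $u\log\q_2=o(\mu)$, we find that
\begin{equation}\label{eq:res}
0<\operatorname*{Res}_{s=1}F(s)\leq2u\,e^{o(\mu)}.
\end{equation}
Let $\nu=(1+\eps)\ell_2u/2$. Since $\ell_2+S_2(\eps)\ll_\eps\log\q_2$, we have $\nu=o(\mu)$, and Lemma \ref{lem:ratio} applied to $L_2$ gives
\begin{equation}\label{eq:F}
|F(1-u+it)|\leq e^{o(\mu)}(|t|+3)^\nu.
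\end{equation}

Let $\Delta=k/\eta^2$. By Mellin inversion,
\[
W(z):=\sum_n\frac{f(n)}n\Big(\frac nx\Big)^{-z}\exp\Big(-\frac{\log^2(n/x)}{4\Delta}\Big)=\frac{2\sqrt{\pi\Delta}}{2\pi i}\int_{(1)}F(1+s)x^se^{\Delta(s-z)^2}ds.
\]
Suppose that $|\re z|\leq4B\eta$, and let $\tau=\im z$. We move the contour to $\sigma=-u$. For $-u\leq\sigma\leq0$ we have $|e^{\Delta(s-z)^2}|\leq e^{o(\mu)}e^{-\Delta(t-\tau)^2}$, because $k=o(\mu)$. The inequality $(|t|+3)^\nu\leq(|\tau|+3)^\nu e^{\nu|t-\tau|}$ gives
\[
\sqrt\Delta\int_\R(|t|+3)^\nu e^{-\Delta(t-\tau)^2}dt\ll(|\tau|+3)^\nu e^{\nu^2/(4\Delta)}.
\]
Here $\nu^2/\Delta\leq(U\ell_2\eta^2)^2\leq U^2$. Indeed, by \eqref{eq:hyp2}, either $\ell_2\eta\leq A\eta\leq1$ or $\ell_2\eta^2\leq\cM\eta^2\leq1$. With \eqref{eq:res} and \eqref{eq:F}, we conclude that
\begin{equation}\label{eq:W}
|W(z)|\leq e^{o(\mu)}\big(e^{-\tau^2/\eta^2}+(|\tau|+3)^\nu x^{-u}\big).
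\end{equation}

\emph{Step 4: the Hal\'asz--Montgomery inequality.} Let $s_1,\dots,s_J$ be points of $\cS$ whose ordinates lie in an interval of length $H_0\geq1$. By \eqref{eq:block}, there are $\omega_j$ of modulus $1$ such that
\[
Jh^{-2k}x^{-(1+\eps)\eta}\leq\sum_n\frac{c(n)}n\sum_{j=1}^J\omega_j\Big(\frac nx\Big)^{1-s_j}.
\]
The Gaussian weight in $W$ is at least $e^{-k/4}$ on the support of $c$. So the Cauchy--Schwarz inequality, \eqref{eq:c} and \eqref{eq:major} give
\[
J^2x^{-2(1+\eps)\eta}\leq e^{o(\mu)}\sum_{i,j}|W(s_i+\bar s_j-2)|.
\]
The ordinates are $\eta$-separated, so \eqref{eq:W} yields
\begin{equation}\label{eq:HM}
Jx^{-2(1+\eps)\eta}\leq e^{o(\mu)}\big(1+JH_0^\nu x^{-u}\big).
\end{equation}

\emph{Step 5: conclusion.} Suppose first that $u=U\eta$. Take all of $\cS$, with $H_0=2BH$. By \eqref{eq:x} and $\ell_2\leq A/2$,
\[
H_0^\nu x^{-u}\leq\exp\big(\tfrac{1+\eps}4u\cM-(\tfrac14+2\eps)u\cM+o(\mu)\big)\leq e^{-17\mu+o(\mu)}.
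\]
On the other hand, $x^{2(1+\eps)\eta}\leq e^{(1+\eps)(1+8\eps)\mu}\leq e^{2\mu}$. So for small $\delta_2$, the last term of \eqref{eq:HM} is absorbed by the left side, and $|\cS|\leq e^{(1+O(\eps))\mu}$.

Suppose next that $u=1<U\eta$. Then $\eta>1/\mu$, so $\eta\leq1/A$ by \eqref{eq:hyp2}; equivalently, $\mu\leq\log H$. Define $H_0\geq1$ by $H_0^\nu=x^{1-2(1+2\eps)\eta}$. Since $x^{-2\eps\eta}\leq e^{-\eps\mu/2}$, the last term of \eqref{eq:HM} is again absorbed. Covering $[-BH,BH]$ by intervals of length $H_0$, we obtain
\begin{equation}\label{eq:subdiv}
|\cS|\leq e^{o(\mu)}x^{2(1+\eps)\eta}(1+H/H_0).
\end{equation}
Write $\log x=(1+\eps)\vartheta\cM/2$, so that $\frac12\leq\vartheta\leq1+8\eps$ by \eqref{eq:x}. We have
\[
\frac A{\ell_2}(1-2\eta)\geq2-A\eta.
\]
For $A\geq4$ this follows from $A\geq2\ell_2$. For $A=3$ we have $\ell_2=1$, and it follows from $\eta\leq\frac13$. Therefore
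\[
\log H_0=\frac{\vartheta\cM}{\ell_2}(1-2\eta)-O(\eps\mu)\geq\vartheta(2\log H-\mu)-O(\eps\mu).
\]
Since $1-2\vartheta\leq0$ and $\log H\geq\mu$, it follows that
\[
\log(H/H_0)\leq(1-2\vartheta)\log H+\vartheta\mu+O(\eps\mu)\leq(1-\vartheta)\mu+O(\eps\mu).
\]
Finally, $x^{2(1+\eps)\eta}=e^{(\vartheta+O(\eps))\mu}$, so \eqref{eq:subdiv} gives $|\cS|\leq e^{(1+O(\eps))\mu}$. \qed

\subsection{Proof of Corollary \ref{cor:standard}}

Unitary Hecke characters satisfy GRC, and the bound in Theorem \ref{thm:main} is symmetric in $\pi$ and $\pi'$. This settles the case $\min\{d,d'\}=1$. In the remaining cases the degrees are $(2,2)$ or $(2,3)$, up to order. By Ramakrishnan \cite[Theorem M]{Ramakrishnan} and Kim and Shahidi \cite[Theorem A]{KS}, the tensor product is then an isobaric sum of at most six unitary cuspidal representations, with matching local factors at every place. Each summand has degree at most $dd'$ and analytic conductor at most $\q$. We apply the first case to each summand and add the results. \qed

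\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

Examples with a similar purpose, for Beurling zeta functions, were given by Broucke and Debruyne \cite{BD}. Fix a small $\eps>0$, and let $h$ be a large power of $2$. We choose a polynomial $\psi$ of degree less than $h$ with $n\asymp h^{1/\nu}$ nonzero coefficients.
\begin{itemize}
\item If $\nu=1$, let $\psi$ be the Rudin--Shapiro polynomial \cite{Rudin}. It has $n=h$ coefficients, each $\pm1$, and $|\psi|^2\leq2n$ on the unit circle.
\item If $\nu=2$, let $\psi(w)=\sum_{j\in E}w^j$, where $E\subset[0,h)$ is a set of $n\asymp\sqrt h$ integers whose pairwise sums are distinct \cite{ET}.
\end{itemize}
In both cases, each integer is a sum of two exponents of $\psi$ in $O(n^2/h)$ ways. Also, the mean of $|\psi|^2$ on the unit circle is $n$, and the mean of $|\psi|^4$ is at most $2n^2$. By the Paley--Zygmund inequality, $|\psi|^2\geq n/2$ on at least one eighth of the circle.

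Let $D=\lceil h/\eps\rceil$ and $g=D+2h$, and define $R>1$ by $R^D=n^{1/2+\eps}$. Let $\delta>0$ be small in terms of $\eps$. In the variable $w=qz$, and for $1\leq t\leq2$, put
\begin{gather*}
f(w)=\frac\delta nw^D\psi(w/R),\qquad f^*(w)=q^{-g}w^{2g}f(q/w),\\
\mathcal{P}_t=1+q^{-g}w^{2g}+t\big(f(w)+f^*(w)\big).
\end{gather*}
Then $\mathcal{P}_t$ is real, has degree $2g$, and satisfies the functional equation.

We first check that $\mathcal{P}_t\in\mathcal{C}_\nu$. Write $\mathcal{P}_t=1+\phi(w)$. The absolute values of the coefficients of $\phi-tf$ sum to $O(q^{-h})$. So those of $\phi$ sum to at most $\frac12$, and $\mathcal{P}_t$ has no zero with $|w|\leq1$; that is, all $|\alpha_j|<q$. The coefficients of $\phi^2$ are $O(\delta^2/h)$. Hence, for $i\geq2$, the polynomial $\phi^i$ has degree $2gi$ and coefficients $O(2^{-i}\delta^2/h)$. Let $f_k$ be the $k$-th coefficient of $f$. Comparing coefficients of $w^k$ in $\log\mathcal{P}_t=\sum_i(-1)^{i-1}\phi^i/i$ gives
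\[
q^{-k}\sum_j\alpha_j^k=-tkf_k+O(\delta^2g/h)=-tkf_k+O(\delta^2/\eps).
\]
If $\nu=1$, then $kf_k\ll\delta/\eps$. If $\nu=2$, then $f_k\geq0$. In either case $\mathcal{P}_t\in\mathcal{C}_\nu$ for small $\delta$.

We now count zeros. On the circle $|w|=R$, both $f^*(w)$ and $q^{-g}w^{2g}$ tend to $0$ as $h\to\infty$, because $R^{2g}=n^{O(1)}$. On one eighth of this circle, $|f(w)|\geq\delta n^\eps/2$. For complex $a$ and $b$, not both zero,
\[
\int_1^2\log|a+tb|\,dt\geq\log\max\{|a|,|b|\}-O(1).
\]
So for some $t\in[1,2]$, the mean of $\log|\mathcal{P}_t|$ over the circle is at least $\frac\eps8\log n-O_\eps(1)\geq1$. In Jensen's formula, each zero contributes at most $\log R$. Hence $\mathcal{P}_t$ has at least $1/\log R\gg g/\log g$ zeros with $|w|\leq R$.

Define $\sigma$ by $q^{1-\sigma}=R$, so that $\sigma\in(\frac12,1)$ for large $h$. We have shown that
\[
\#\{j\colon|\alpha_j|\geq q^\sigma\}\gg\frac g{\log g},\qquad\text{while}\qquad(q^{2g})^{1-\sigma}=R^{2g}=g^{1/\nu+O(\eps)}.
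\]
Given $c<\nu$, take $\eps$ small enough and let $h\to\infty$. \qed

\end{document}
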